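\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\renewcommand{\Re}{\operatorname{Re}}
\title{Nesting numbers for critical random-cluster models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The loops of the self-dual random-cluster model on $\Z^2$ are the lattice counterparts of the conformal loop ensemble $\mathrm{CLE}_\kappa$, where $\sqrt q=-2\cos(4\pi/\kappa)$. For every $q\in(0,4]$ we calculate exactly the distribution of the number of loops surrounding a vertex of a cylinder of finite circumference. Its generating function is a determinant, which we estimate up to constant factors. For every real $q\in[1,4)$ we deduce that the nesting predictions of Cardy and Ziff and of Kenyon and Wilson hold in the plane with bounded errors, and that the center of a box of radius $r$ lies in the FK gasket with probability of order
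$$r^{-(8-\kappa)(3\kappa-8)/(32\kappa)}.$$
At $q=4$ the same determinant gives an additional factor $(\log r)^{-1/16}$.
\end{abstract}

\section{Introduction}

The self-dual random-cluster (FK) model with cluster weight $q\in(0,4]$ is a random set of open edges of the square lattice, weighted by $q^{\#\text{clusters}}\sqrt q^{\,\#\text{open edges}}$. It is known to be critical when $q\ge1$. The boundaries between its clusters and dual clusters are disjoint loops, and by Euler's formula the weight of a configuration is proportional to $n^{\#\text{loops}}$, where $n=\sqrt q$. Throughout we write
$$
n=2\cos\mu,\qquad 0\le\mu<\frac\pi2,\qquad \kappa=\frac{4\pi}{\pi-\mu},\qquad
\Delta(\theta)=\frac{\theta^2-\mu^2}{2\pi(\pi-\mu)}.
$$

Schramm, Sheffield and Wilson \cite{SSW} found the law of the decrement $B$ of the log conformal radius between consecutive $\mathrm{CLE}_\kappa$ loops around a point, confirming predictions of Cardy and Ziff \cite{CZ} and of Kenyon and Wilson. In our notation their result is
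$$\E[e^{\Delta(\theta)B}]=\frac{\cos\mu}{\cos\theta}.$$
Suppose that each loop which surrounds a given point, and has size between $1$ and $r$, is given the factor $\cos\theta/\cos\mu$. By renewal theory, the expected product is of order $r^{-\Delta(\theta)}$. The choice $\theta=\pi/2$ forbids such loops, and
$$\alpha:=\Delta(\pi/2)=\frac{(8-\kappa)(3\kappa-8)}{32\kappa}$$
is the codimension of the gasket, as predicted by Duplantier \cite{Du}. It was proposed in \cite{SSW}, as a heuristic, that the same orders of magnitude hold on the lattice.

For $1\le q\le4$, convergence of the loops to $\mathrm{CLE}_\kappa$ has recently been established in the preprint \cite{O1}, and for $q=4$ also in \cite{ADHLM}. The exponent $\alpha$ was derived for $q=4$ in \cite{CDH} from the Gaussian limit of the six-vertex model \cite{DKLM}, and the case $1\le q\le4$ is announced in \cite{DKLM}. Scaling limits lose a factor $1+o(1)$ at each of $\log r$ scales, so they determine lattice probabilities only up to a factor $r^{o(1)}$. The only bulk estimate of exact order that we have found in the literature is for the Ising case $q=2$ \cite{Wu}. We obtain the exact order for all $q$ by solving the problem at finite size. No scaling limit is used.

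For $L=2M\ge2$, consider the model on the infinite cylinder $\Z^2/(M,M)\Z$. The \textbf{nesting number} $N$ is the number of contractible loops surrounding the origin. Let
$$Z_L(\theta)=\E_L\bigl[(\cos\theta/\cos\mu)^N\bigr].$$
To state the formula for $Z_L$, define
$$
\vartheta_a(s)=2\arctan\bigl(\cot(a\mu)\tanh(\mu s)\bigr),\qquad
h(s)=\frac{\mu}{2\pi\sin(\mu(1-is))},
$$
with the limiting values $2\arctan(s/a)$ and $1/(2\pi(1-is))$ when $\mu=0$. Given $\varphi$, the \textbf{Bethe equations} for real numbers $s_1<\dots<s_M$ are
\begin{equation}\label{bethe}
\zeta(s_j)=j-\frac{M+1}2,\qquad\text{where}\quad
2\pi\zeta(s)=2\varphi+L\vartheta_{1/2}(s)-\sum_{k=1}^M\vartheta_1(s-s_k).
\end{equation}

\begin{theorem}\label{exact}
Let $0<q\le4$. The Bethe equations with $\varphi=\mu$ have a solution for which, for all $\theta\in\C$,
$$
Z_L(\theta)=\frac{D(\theta)}{D(\mu)},\qquad
D(\theta)=\det_{1\le j,k\le M}\Bigl[\zeta'(s_j)\delta_{jk}+e^{i\theta}h(s_j-s_k)+e^{-i\theta}h(s_k-s_j)\Bigr].
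$$
\end{theorem}

For example, when $q=4$ and $L=4$ the roots are $\pm1/(2\sqrt3)$, and $Z_4=(w^2+68w+292)/432$ with $w=2\cos\theta$.

For $r\ge2$ put
$$
\Phi_r(\theta)=\begin{cases}r^{-\Delta(\theta)},&q<4,\\
r^{-\Delta(\theta)}(\log r)^{-\theta^2/(4\pi^2)},&q=4.\end{cases}
$$
We write $\asymp$ when the ratio of the two sides lies between positive constants that do not depend on the size of the system.

\begin{theorem}\label{cylinder}
Let $0<q\le4$. Then $|Z_L(\theta)|\asymp|\Phi_L(\theta)|$, uniformly for $\theta$ in compact subsets of the strip $|\Re\theta|\le\pi/2$.
\end{theorem}

For $q\ge1$ these estimates pass to the plane. Let $\P$ be the critical measure on $\Z^2$. Let $\P^\xi_r$ be the measure on $B_r=[-r,r]^2$ with boundary condition $\xi$, where $\xi=1$ means wired. Let $N_r$ be the number of loops contained in $B_r$ that surround the origin.

\begin{theorem}\label{plane}
Let $1\le q\le4$. For each $\theta\in[\mu,\pi/2]$,
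\begin{equation}\label{mgf}
\E\bigl[(\cos\theta/\cos\mu)^{N_r}\bigr]\asymp\Phi_r(\theta).
\end{equation}
The expected number of loops is
\begin{equation}\label{mean}
\E[N_r]=\frac{\mu\cot\mu}{\pi(\pi-\mu)}\log r+\frac{1_{\{q=4\}}}{2\pi^2}\log\log r+O(1),
\end{equation}
where $\mu\cot\mu=1$ at $\mu=0$. Finally, for $r,|z|\ge2$,
\begin{equation}\label{gasket}
\P^1_r[0\leftrightarrow\partial B_r]\asymp\Phi_r(\pi/2),\qquad
\P[0\leftrightarrow z]\asymp\Phi_{|z|}(\pi/2)^2.
\end{equation}
\end{theorem}

The coefficient of $\log r$ in \eqref{mean} is the Cardy--Ziff constant.

The closest predecessor of Theorem~\ref{exact} is a conjecture of Mitra and Nienhuis \cite{MN}, which expresses $Z_L$ at $q=1$ through the Pascal matrix. Strips and cylinders were also used recently by Zhou \cite{Zh} for the half-plane one-arm probability at $q=1$, and in \cite{O2} for nesting exponents of honeycomb polygons. The denominator $D(\mu)$ is of the type of the Gaudin--Korepin norm determinant \cite{KBI}.

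We end with the consequences for the Potts model. With a monochromatic boundary, the magnetization at a vertex is $1-1/q$ times the probability that the vertex lies in the \textbf{FK gasket}, the cluster of the boundary. The spin correlation is the same multiple of the connection probability. Thus \eqref{gasket} says that on a grid of mesh $\eps$ these quantities are of order $\eps^{\alpha}$ and $\eps^{2\alpha}$. This proves the heuristic of \cite{SSW} for every real $q\in[1,4)$. At $q=4$ the heuristic fails by the factors $|\log\eps|^{-1/16}$ and $|\log\eps|^{-1/8}$, as predicted by renormalization group arguments \cite{CNS,SS}.

\section{Transfer matrices and determinants}

\subsection{Reduction to link patterns}

Draw the cylinder as $\C/L\Z$, tiled by unit squares whose corners are alternately primal and dual vertices. The loops cross each square in one of two ways. A tile of type I joins the midpoints of its west and north sides, and those of its south and east sides. A tile of type II joins west to south and north to east. For $\mu>0$ we give these tiles the weights
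$$a(x)=\sin(\mu/2+x)\qquad\text{and}\qquad b(x)=\sin(\mu/2-x),$$
respectively. Contractible loops have weight $n$, and noncontractible loops have weight $2\cos\varphi$, where $0\le\varphi<\pi/2$. The FK model is the case $x=0$, $\varphi=\mu$.

A \textbf{link pattern} is an isotopy class of $M$ disjoint arcs in the lower half-cylinder which pair up the points $\frac12,\dots,L-\frac12$. It is determined by the left endpoints of its arcs, which can be any $M$ of these points. The transfer matrix $T(x)$ adds a row of tiles to a link pattern and replaces closed loops by their weights. A tall enough stack of rows can produce any link pattern, whatever lies beneath it. Hence $T(x)$ is a primitive nonnegative matrix when $|x|<\mu/2$ and $n>0$.

Let $T'(x)$ be the six-vertex transfer matrix with weights $a(x),b(x),\sin\mu$, restricted to rows with $M$ up arrows, and with a factor $e^{\pm i\varphi}$ for the direction of the horizontal arrow crossing a fixed vertical seam. We recall a standard comparison \cite{BKW,MS}.

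\begin{lemma}\label{sixv}
The matrices $T(x)$ commute, and $T(x)$ has the same characteristic polynomial as $T'(x)$.
\end{lemma}
\begin{proof}
Sum over the orientations of all arcs and loops, with a factor $e^{\pm i\mu/4}$ for each left or right quarter turn and $e^{\pm i\varphi}$ for each crossing of the seam. Closed loops receive their correct weights. Summing over the two tile types gives the vertex weights $a$, $b$ and $e^{\pm ix}\sin\mu$, and the last two occur equally often in each row. Orienting link patterns in the same way therefore gives a square matrix $\iota$, independent of $x$, with $\iota T(x)=T'(x)\iota$.

The entries of $\iota$ are Laurent polynomials in $e^{i\mu/2}$. The terms of highest degree come from orienting every arc from left to right, and they form a monomial matrix. So $\iota$ is invertible for generic $\mu$. The matrices $T'(x)$ commute \cite{KBI}, and the lemma follows for all $\mu$ by continuity.
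\end{proof}

Let $\Psi$ be the Perron--Frobenius eigenvector of $T(0)$. By the lemma, $T(x)\Psi=\Lambda(x)\Psi$, where $\Lambda$ lies in the $(L+1)$-dimensional space
$$\mathcal T=\operatorname{span}\{e^{ikx}:k=-L,-L+2,\dots,L\}.$$
Since $T(\pm\mu/2)$ is a nonzero multiple of a rotation, $\Lambda(\pm\mu/2)\ne0$.

Now take $\varphi=\mu$. A half-turn about the origin preserves both tile types, so the upper half-cylinder is also described by $\Psi$. Let $(\lambda,\lambda')$ be the collection of loops formed by a link pattern $\lambda$ and the half-turn of $\lambda'$, and let $\#$ be their number. Every loop surrounding the origin meets the real axis. Letting the length of a finite cylinder with free ends tend to infinity, we obtain
\begin{equation}\label{pairing}
Z_L(\theta)=\sum_{\lambda,\lambda'}\Psi_\lambda\Psi_{\lambda'}\,
n^{\#(\lambda,\lambda')-N(\lambda,\lambda')}(2\cos\theta)^{N(\lambda,\lambda')},
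\end{equation}
with $\Psi$ normalized so that $Z_L(\mu)=1$. Up to a scalar, $T(0)$ depends only on $n$, and it remains primitive at $n=2$. Thus $Z_L(\theta)$ is continuous in $\mu\in[0,\pi/2)$.

\subsection{A marked row}

We keep $\varphi=\mu>0$. In this subsection we relate nesting to the winding of a noncontractible loop.

Consider a simple noncontractible loop with a horizontal tangent at a marked point $p$. Lift it to a curve $\eta$ in $\C$ with $\eta(t+1)=\eta(t)+L$. The function $\arg(\eta(t')-\eta(t))$, for $t<t'$, has a unique continuous branch that vanishes when $t'=t+1$. Letting $t'\downarrow t$ gives a continuous real-valued tangent angle. Write $m\pi$ for its value at $p$. The integer $m$ is unchanged by isotopies which preserve the horizontal tangent at $p$.

Fix $\tau=-e^{i\psi}$. We give a collection of loops the weight $n^{\#}\tau^{-m}$ if the loop through $p$ is noncontractible, and the weight $0$ otherwise. Insert one row with parameter $x$ between $\lambda$ and $\lambda'$, and let $p$ be the midpoint of the vertical side above the origin. Define $F(x)$ to be the total weight, summed against $\Psi_\lambda\Psi_{\lambda'}$. Then $F\in\mathcal T$.

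\begin{lemma}\label{marked}
As $y\to0$,
\begin{equation}\label{shift}
\Lambda(y-\tfrac\mu2)F(y+\tfrac\mu2)=\tau\,\Lambda(y+\tfrac\mu2)F(y-\tfrac\mu2)+O(y^L).
\end{equation}
Moreover,
\begin{equation}\label{braid}
\lim_{x\to\pm i\infty}(2e^{\pm ix})^LF(x)=n\,Z_L(\psi\mp\mu).
\end{equation}
\end{lemma}
\begin{proof}
Insert two rows, the lower with parameter $y+\mu/2$ and the upper with parameter $y-\mu/2$. The weights of types I and II are $\sin(\mu+y)$ and $-\sin y$ in the lower row, and $\sin y$ and $\sin(\mu-y)$ in the upper row. Cut the two rows along the vertical line through the origin. The result is a product $C^L$ of $L$ columns of two tiles each.

Call a linear combination of diagrams \emph{capped} if in each diagram the two west ends are joined to each other. A column with type I below type II is capped, and the other three choices have weights divisible by $\sin y$. So $C=(\sin y)X+(\text{capped})$, where $X$ has bounded coefficients near $y=0$.

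Now join the two east ends of a column. The three uncapped choices then give the same diagram, in which the lower west end is joined to the south and the upper west end to the north. One of the three also contains a small loop. Their total weight is
$$\sin(\mu+y)\sin y-\sin y\,\sin(\mu-y)-n\sin^2y=0.$$
Thus a column placed to the west of a capped combination yields a capped combination. By induction, $C^L=(\sin y)^LX^L+(\text{capped})$.

Glue the cut back together, and put the mark on the cut in either the lower or the upper row. The unmarked row acts on $\Psi$ by its eigenvalue. The two totals are therefore $\Lambda(y-\frac\mu2)F(y+\frac\mu2)$ and $\Lambda(y+\frac\mu2)F(y-\frac\mu2)$. In a capped diagram both marks lie on the same loop, and $m$ is larger by one at the upper mark. This proves \eqref{shift}.

Next let $A=ie^{-i\mu/2}$, so that $-A^2-A^{-2}=n$. As $x\to+i\infty$, a tile multiplied by $2e^{ix}$ tends to $A\cdot\mathrm I+A^{-1}\cdot\mathrm{II}$, which is Kauffman's resolution of a crossing \cite{Ka}. The marked row becomes a horizontal circle through $p$ which passes over the loops of $(\lambda,\lambda')$.

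A contractible loop avoiding $p$ contributes the factor $n$, so the total weight is invariant under the second Reidemeister move away from $p$. We may thus move the loops of $(\lambda,\lambda')$ by any isotopy of the cylinder punctured at $p$. Shrink the $N$ loops surrounding $p$ to small concentric circles. Move all the other loops off the horizontal circle; each of these contributes $n$.

The innermost small circle crosses the horizontal circle twice. Resolving the two crossings by different tile types puts $p$ on a contractible loop, which has weight $0$. Resolving both by type I replaces the small circle by an S-shaped bend of the horizontal strand, which lowers $m$ by one. Resolving both by type II raises $m$ by one. Hence the small circle can be removed at the cost of the factor
$$A^2\tau+A^{-2}\tau^{-1}=2\cos(\psi-\mu).$$
After all $N$ circles are removed, the horizontal circle has $m=0$ and weight $n$. Comparison with \eqref{pairing} gives \eqref{braid} at $+i\infty$. At $-i\infty$ the same argument applies with $A^{-1}$ in place of $A$.
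\end{proof}

\noindent\textbf{Remark:} Equation \eqref{shift} is a loop version of the discrete functional equations of Aufgebauer and Kl\"umper \cite{AK}. In the sine-Gordon and sinh-Gordon models, ratios of one-point functions with shifted charges have been expressed through linear equations with twisted kernels \cite{JMS,NS}. Our use of \eqref{shift} and \eqref{braid} is a lattice analogue of that idea.

\subsection{The Bethe roots}

We need to locate every root, including the extreme ones, to within a bounded number of spacings. We continue the roots from the free-fermion point, in the tradition of Yang and Yang (see \cite{DKKMT}), and treat $\zeta$ in the manner of Destri and de Vega \cite{DV}.

\begin{lemma}\label{roots}
Let $0<\mu_0<\pi/2$. The equations \eqref{bethe} have a solution which is real-analytic as $(\mu,\varphi)$ runs along the segment from $(\pi/2,0)$ to $(\mu_0,\mu_0)$. At the end of the segment $\zeta'(s_j)>0$ for all $j$, and with $\ell_j=s_{j+1}-s_j$,
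\begin{equation}\label{spacing}
\begin{gathered}
s_1=-\tfrac1\pi\log L+O(1),\qquad s_M=\tfrac1\pi\log L+O(1),\qquad \sum_{j<M}\ell_j^2=O(1),\\
1/\zeta'(s_j)=\ell_j+O(\ell_j^2)\quad(j<M),\qquad 1/\zeta'(s_M)=O(1).
\end{gathered}
\end{equation}
The constants are uniform in $L$, and in $\mu_0$ bounded away from $\pi/2$.
\end{lemma}
\begin{proof}
The Fourier transform of $\vartheta_a'/2\pi$ is $\sinh((\frac\pi{2\mu}-a)\omega)/\sinh\frac{\pi\omega}{2\mu}$. Put $k=\vartheta_1'/2\pi$ and
$$\rho(s)=\frac1{2\cosh\pi s},\qquad R(s)=\int_0^s\rho,\qquad\gamma=\frac{\pi-2\mu}{2(\pi-\mu)}.$$
Then $\hat\rho=1/(2\cosh\frac\omega2)$, $R(\infty)=\frac14$ and $\rho=\frac12\cos(2\pi R)$. The inverse of the operator $1+k*$ is $1-g*$, where
$$\hat g(\omega)=\hat\rho(\omega)\,\frac{\sinh((\frac\pi{2\mu}-1)\omega)}{\sinh((\frac\pi{2\mu}-\frac12)\omega)},$$
and this inverse maps $\vartheta_{1/2}'/2\pi$ to $\rho$. The last fraction is the transform of a nonnegative function of mass $2\gamma$. Therefore $g\ge0$, $\|g\|_1=\gamma$, $\|g'\|_1\le2\gamma$ and $\|g''\|_1=O(1)$.

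Given a solution, let $S(s)=\frac12\sum_j\operatorname{sgn}(s-s_j)$ and $u=S-\zeta$. The definition of $\zeta$ reads $\zeta=\varphi/\pi+L\vartheta_{1/2}/2\pi-k*S$, so
\begin{equation}\label{counting}
\zeta=\sigma+LR-g*u,\qquad \sigma=\frac{\varphi}{2(\pi-\mu)}.
\end{equation}
Set
$$t=\frac12-\sigma-\frac\gamma2=\frac{\pi-2\varphi}{4(\pi-\mu)}.$$
On the segment we have $0<t\le\frac12$. We also have $t\ge\gamma/2$, because $\varphi\le\mu$. Since $\gamma\le\frac12$, it follows that $\sin\pi t\ge\sqrt2\,\gamma$, and in particular $\sin\pi t>\gamma$.

We claim that for small enough $\eps>0$, a solution with $\|u\|_\infty\le\frac12+\eps$ in fact has $\|u\|_\infty\le\frac12$, and has $\zeta'>0$ on $[s_1,s_M]$. Consider any $s$ with $|\zeta(s)|\le(M-1)/2$. By \eqref{counting}, $|LR(s)|\le L/4-(t-\gamma\eps)$, and hence
$$L\rho(s)\ge M\sin\frac{\pi(t-\gamma\eps)}M\ge\sin\pi(t-\gamma\eps)>\gamma(1+2\eps)\ge|\zeta'(s)-L\rho(s)|.$$
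So $\zeta$ can pass through these levels only upwards. It is therefore increasing on $[s_1,s_M]$, which gives $|u|\le\frac12$ there. For $s>s_M$ we have $S=M/2$ and
$$\frac{M-1}2<\zeta(s)\le\frac{M+1}2-(t-\gamma\eps),$$
so again $|u|\le\frac12$. The case $s<s_1$ is similar, and the claim follows.

For such a solution the Jacobian of \eqref{bethe} is $\zeta'(s_j)\delta_{jl}+k(s_j-s_l)$. It is positive definite since $\hat k\ge0$, so the solution continues analytically to nearby parameters. The norm $\|u\|_\infty$ varies continuously, and by the claim it stays at most $\frac12$. The bound $|LR(s_j)|\le L/4-t$ keeps the roots in a compact set, and they cannot collide because the values $\zeta(s_j)$ are distinct. At $(\pi/2,0)$ we have $\zeta=LR$, which gives a solution with $\|u\|_\infty=\frac12$. This solution therefore continues along the whole segment.

Now apply the estimates above with $\eps=0$. On $[s_1,s_M]$ they give
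$$L\rho\ge\sin\pi t,\qquad\zeta'\asymp L\rho,\qquad|\zeta''|=O(\zeta').$$
By \eqref{counting}, both $L/4-LR(s_M)$ and $L/4+LR(s_1)$ lie in $[t,1]$, which locates $s_1$ and $s_M$. Since $\zeta'$ is bounded below and has integral $1$ over $[s_j,s_{j+1}]$, we have $\ell_j=O(1)$. Since $\log\zeta'$ is Lipschitz, $1/\zeta'(s_j)=\ell_j+O(\ell_j^2)$. Finally,
$$\sum_{j<M}\ell_j^2=O\Bigl(\int_{s_1}^{s_M}\frac{ds}{L\rho(s)}\Bigr)=O(1).\qedhere$$
\end{proof}

\begin{lemma}\label{eigen}
For these roots put $x_j=i\mu s_j$. Then $\Lambda=\Lambda_++\Lambda_-$, where
$$
\Lambda_+(x)=e^{i\varphi}a(x)^L\prod_j\frac{\sin(\mu-x+x_j)}{\sin(x-x_j)},\qquad
\Lambda_-(x)=e^{-i\varphi}b(x)^L\prod_j\frac{\sin(\mu+x-x_j)}{\sin(x_j-x)}.
$$
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{ratio}
\Lambda_+(i\mu s)/\Lambda_-(i\mu s)=(-1)^Me^{2\pi i\zeta(s)},
\end{equation}
so \eqref{bethe} implies that the poles of $\Lambda_++\Lambda_-$ cancel. Under this condition the algebraic Bethe ansatz \cite{KBI} provides a vector $v$, continuous in all the data but possibly zero, with $T'(x)v=(\Lambda_+(x)+\Lambda_-(x))v$.

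At $\mu=\pi/2$, the coordinate of $v$ with down arrows at $y_1<\dots<y_M$ is a nonzero constant times $\det(z_j^{y_l})$, where $z_j=a(x_j)/b(x_j)$. At the start of our segment $z_j=e^{2\pi i(j-(M+1)/2)/L}$. The determinant is then a constant times $\prod_{j<l}\sin(\pi(y_l-y_j)/L)$, which is positive. So $v$ is the Perron--Frobenius vector of $T'(x)$.

Fix a small real $x\ne0$. By continuity, $\Lambda_+(x)+\Lambda_-(x)$ remains the dominant eigenvalue of $T'(x)$ near the start of the segment. By Lemma~\ref{sixv} it equals $\Lambda(x)$ there. Both are analytic along the rest of the segment, since $\Lambda(x)$ is a simple eigenvalue of $T(x)$. Hence they agree along the segment for small real $x$, and so for all $x$.
\end{proof}

\subsection{Wiener--Hopf determinants}

Let $w$ be a bounded function on $\R$ with $w-1$ integrable, and let $\nu$ be a finite positive measure. Write $W_\nu(w)$ for the identity plus the integral operator on $L^2(\nu)$ with kernel
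$$\frac1{2\pi}\int(w(\omega)-1)e^{i\omega(s-s')}\,d\omega.$$
When $\nu$ is Lebesgue measure on $[0,\ell]$, we replace the subscript $\nu$ by $\ell$. Then $W_\ell(w)=PwP$, where $w$ acts as a Fourier multiplier and $P$ is the projection onto $L^2[0,\ell]$. For operators, $\|\cdot\|_1$ is the trace norm and $\Re$ is the Hermitian part.

Suppose that $w-1=\beta\chi^2$, with $\beta$ bounded and $0\le\chi\in L^2$. Put $e_s(\omega)=(2\pi)^{-1/2}\chi(\omega)e^{-i\omega s}$, and let $Q_\nu=\int e_se_s^*\,d\nu(s)$, an operator on $L^2(\R)$. By Plancherel's theorem, $\|Q_\ell\|\le\|\chi\|_\infty^2$.

\begin{lemma}\label{measure}
Suppose that $\Re W_\nu(w)\ge\delta$ and $\Re W_\ell(w)\ge\delta$, where $\delta>0$, and that $\|\beta\|_\infty$, $\|\chi\|_\infty$ and $\|Q_\nu-Q_\ell\|_1$ are at most $K$. Then $|\det W_\nu(w)|\asymp|\det W_\ell(w)|$, with constants depending only on $\delta$ and $K$.
\end{lemma}
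\begin{proof}
Let $Vf=\int f(s)e_s\,d\nu(s)$. Then $W_\nu=1+V^*\beta V$ and $Q_\nu=VV^*$, so $\det W_\nu=\det(1+\beta Q_\nu)$. The inverse
$$(1+\beta Q_\nu)^{-1}=1-\beta VW_\nu^{-1}V^*$$
has bounded norm. Since $|\det(1+X)|\le e^{\|X\|_1}$, the ratio
$$\det W_\ell/\det W_\nu=\det\bigl(1+(1+\beta Q_\nu)^{-1}\beta(Q_\ell-Q_\nu)\bigr)$$
is bounded. The same argument bounds its reciprocal.
\end{proof}

The next lemma is a weak form of the classical Szeg\H o and localization theorems (compare \cite{BW}).

\begin{lemma}\label{szego}
Let $v$ be continuous on $\R$ and smooth on each closed half-line, and suppose that $v$ and its derivatives decay exponentially. If $\Re(we^{tv})\ge\delta>0$ for all $t\in[0,1]$, then
$$\log\left|\frac{\det W_\ell(we^v)}{\det W_\ell(w)}\right|=\frac\ell{2\pi}\Re\int v+O(1).$$
The same holds for $\ell\times\ell$ Toeplitz determinants when $v$ is smooth on the circle.
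\end{lemma}
\begin{proof}
With $w_t=we^{tv}$,
$$\frac d{dt}\log\det W_\ell(w_t)=\tr(PvP)+\tr\bigl(W_\ell(w_t)^{-1}Pw_t(1-P)vP\bigr).$$
The first term is $\frac\ell{2\pi}\int v$. Since $\|W_\ell(w_t)^{-1}\|\le1/\delta$, it suffices to bound $\|(1-P)vP\|_1$.

After reflections, $(1-P)vP$ is a sum of compressions of two Hankel operators on $L^2(0,\infty)$. Their kernels are $H(s+s')$, where $H(s)=\frac1{2\pi}\int v(\omega)e^{\pm i\omega s}d\omega$. The function $\omega^2v$ is $C^2$ and its third derivative has bounded variation, so $H''(r)=O((1+r)^{-4})$. We have
$$H(s)=\int_0^\infty(r-s)_+H''(r)\,dr.$$
The kernel $(r-s-s')_+$ is a reflection of the square of the Volterra operator on $[0,r]$, so it has trace norm $O(r^2)$. As $r^2|H''(r)|$ is integrable, both Hankel operators are trace class. In the Toeplitz case they are trace class because the Fourier coefficients of $v$ decay rapidly.
\end{proof}

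\section{Proofs of main results}

\begin{proof}[Proof of Theorem~\ref{exact}]
Suppose first that $\mu/\pi$ is irrational, and take the roots from Lemma~\ref{roots}. Equation \eqref{shift} imposes $L$ linear conditions on $F\in\mathcal T$. At $\tau=0$ they say that $F$ vanishes to order $L$ at $\mu/2$, so they are independent. For all but finitely many $\tau$ the solution space is therefore one-dimensional. We now write down a solution.

Let $G(x)=c_0+\sum_{k=1}^Mc_k(\cot(x-x_k)+i)$, and set
$$\tilde F(x)=\Lambda(x)G(x)+\tau\Lambda_+(x)G(x-\mu)+\tau^{-1}\Lambda_-(x)G(x+\mu).$$
The function $\Lambda_\mp$ vanishes to order $L$ at $\pm\mu/2$. Hence, up to $O(y^L)$,
$$\frac{\tilde F}\Lambda(y+\tfrac\mu2)=G(y+\tfrac\mu2)+\tau G(y-\tfrac\mu2),\qquad
\frac{\tilde F}\Lambda(y-\tfrac\mu2)=G(y-\tfrac\mu2)+\tau^{-1}G(y+\tfrac\mu2),$$
and $\tilde F$ satisfies \eqref{shift}. It is $\pi$-periodic and is $O(e^{L|\operatorname{Im}x|})$ at $\pm i\infty$, so it lies in $\mathcal T$ as soon as it has no poles.

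The poles of $G(x\mp\mu)$ are canceled by zeros of $\Lambda_\pm$. It remains to consider the points $x_j$. Let $r_j$ be the residue of $\Lambda_+$ at $x_j$, so that the residue of $\Lambda_-$ is $-r_j$. By \eqref{ratio}, $\Lambda(x_j)=r_jd_j$ with $d_j=2\pi\zeta'(s_j)/\mu$. The residue of $\tilde F$ at $x_j$ is thus $r_j$ times
$$d_jc_j-e^{i\psi}G(x_j-\mu)+e^{-i\psi}G(x_j+\mu)=(U_+c)_j-2ic_0\sin\psi.$$
Here $c=(c_1,\dots,c_M)$, and with $x_{jk}=x_j-x_k$,
\begin{align*}
(U_\pm)_{jk}&=d_j\delta_{jk}+e^{i\psi}\bigl(\cot(\mu-x_{jk})\mp i\bigr)+e^{-i\psi}\bigl(\cot(\mu+x_{jk})\pm i\bigr)\\
&=d_j\delta_{jk}+e^{\pm ix_{jk}}\left(\frac{e^{i(\psi\mp\mu)}}{\sin(\mu-x_{jk})}+\frac{e^{-i(\psi\mp\mu)}}{\sin(\mu+x_{jk})}\right).
\end{align*}
The first line shows that $U_-=U_+-4\sin\psi\,\mathbf 1\mathbf 1^T$. The second shows that $\det U_\pm=(2\pi/\mu)^MD(\psi\mp\mu)$.

All the residues vanish if we choose $c_0=\det U_+$ and $c=2i\sin\psi\,\adj(U_+)\mathbf 1$. Then $G(+i\infty)=\det U_+$, and
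$$G(-i\infty)=\det U_+-4\sin\psi\,\mathbf 1^T\adj(U_+)\mathbf 1=\det U_-.$$
As $x\to\pm i\infty$ we have $(2e^{\pm ix})^L\Lambda_+\to e^{i\mu}$ and $(2e^{\pm ix})^L\Lambda_-\to e^{-i\mu}$. Therefore
$$\lim_{x\to\pm i\infty}(2e^{\pm ix})^L\tilde F(x)=2\bigl(\cos\mu-\cos(\psi+\mu)\bigr)\det U_\pm.$$
For generic $\psi$ the functions $F$ and $\tilde F$ are linearly dependent. Comparing with \eqref{braid} gives
$$Z_L(\psi-\mu)D(\psi+\mu)=Z_L(\psi+\mu)D(\psi-\mu).$$

To see that $D$ is not zero, note that
\begin{equation}\label{hhat}
h(s)=\frac1{2\pi}\int\hat h(\omega)e^{i\omega s}d\omega,\qquad
\hat h(\omega)=\frac{e^{-\omega}}{1+e^{-\pi\omega/\mu}}\in[0,e^{-|\omega|}],
\end{equation}
with $\hat h=e^{-\omega}1_{\{\omega>0\}}$ when $\mu=0$. For $|\Re\theta|\le\pi/2$ the matrix defining $D(\theta)$ therefore has positive definite Hermitian part, and $D(\theta)\ne0$.

The meromorphic function $Z_L/D$ has the periods $2\mu$ and $2\pi$, so it is constant. The constant is fixed by $Z_L(\mu)=1$.

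Any other $\mu\in[0,\pi/2)$ is a limit of values with $\mu/\pi$ irrational. By \eqref{spacing}, for fixed $L$ the roots converge along a subsequence. The limit satisfies \eqref{bethe} and \eqref{spacing}, and the formula persists by the continuity of $Z_L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cylinder}]
All estimates below are uniform for $\theta$ in a compact subset of the strip. Since $Z_L$ has no zeros in the strip, we may assume that $L$ is large. Let
$$w(\omega)=1+e^{i\theta}\hat h(\omega)+e^{-i\theta}\hat h(-\omega),\qquad
\nu=\sum_j\frac{\delta_{s_j-s_1}}{\zeta'(s_j)},\qquad \ell=\lceil s_M-s_1\rceil.$$
Then $D(\theta)=\det W_\nu(w)\prod_j\zeta'(s_j)$ and $\ell=\frac2\pi\log L+O(1)$. Since $\Re w\ge1$, both $W_\nu(w)$ and $W_\ell(w)$ have Hermitian part at least $1$.

Take $\chi=e^{-|\omega|/2}$, which is allowed by \eqref{hhat}. The map $s\mapsto e_se_s^*$ is bounded and Lipschitz in trace norm. Comparing each atom of $\nu$ with the interval to its right, and using \eqref{spacing}, we get
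$$\|Q_\nu-Q_\ell\|_1=O\Bigl(1+\sum_{j<M}\ell_j^2\Bigr)=O(1).$$
By Lemma~\ref{measure}, we may replace $W_\nu(w)$ by $W_\ell(w)$.

Let $I(\theta)=\frac1{2\pi}\int\log w$. For $\mu>0$, put $c=(\pi-\mu)/\mu$. Then
$$w(\omega)=\frac{2\cosh\frac{c\omega+i\theta}2\,\cosh\frac{\omega-i\theta}2}{\cosh\frac{\pi\omega}{2\mu}}.$$
The symmetric integral of $\tanh\frac{c\omega+i\theta}2$ over $\R$ is $2i\theta/c$, so
$$I'(\theta)=\frac i{4\pi}\left(\frac{2i\theta}c+2i\theta\right)=-\frac\theta{2(\pi-\mu)}.$$
Hence
\begin{equation}\label{rate}
\ell\,\bigl(I(\theta)-I(\mu)\bigr)=-\tfrac\pi2\ell\,\Delta(\theta)=-\Delta(\theta)\log L+O(1).
\end{equation}
By dominated convergence this also holds for $\mu=0$.

If $\mu>0$, then $\log w$ is smooth. Lemma~\ref{szego}, applied to the symbol $1$ with $v=\log w$, gives $|\det W_\ell(w)|\asymp|e^{\ell I(\theta)}|$. Together with \eqref{rate}, this proves the theorem for $q<4$.

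If $\mu=0$, then $\log w$ jumps by $i\theta$ at the origin, since $w(0\pm)=1+e^{\pm i\theta}$. Let
$$J(\omega)=\frac{i\theta}2\Bigl(\operatorname{sgn}\omega-\frac\omega\pi\Bigr),\qquad w_0=e^{\chi_0J},$$
where $0\le\chi_0\le1$ is smooth and even, equals $1$ near $0$, and is supported in $[-1,1]$. The function $v=\log w-\chi_0J$ is continuous and has the same integral as $\log w$. The arguments of $w$ and $w_0$ stay away from $\pm\pi/2$. So Lemma~\ref{szego} applies, and gives
$$|\det W_\ell(w)|\asymp|e^{\ell I(\theta)}\det W_\ell(w_0)|.$$

Let $\nu'$ be counting measure on $\{0,\dots,\ell-1\}$. Then $W_{\nu'}(w_0)$ is the Toeplitz matrix with symbol $w_0$ on $[-\pi,\pi]$. Now take a smooth $\chi$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. With $z=\omega-\omega'$, the kernel of $Q_\ell-Q_{\nu'}$ is
$$(1-e^{-i\ell z})\,\frac{\chi(\omega)\chi(\omega')}{2\pi}\left(\frac1{iz}-\frac1{1-e^{-iz}}\right).$$
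This is the difference between a fixed smooth compactly supported kernel and a unitary conjugate of it, so its trace norm is bounded. By Lemma~\ref{measure} we may pass to the Toeplitz determinant.

The function $(1-\chi_0)J$ is smooth on the circle and has mean zero. By Lemma~\ref{szego} we may therefore replace the symbol $w_0$ by $e^J$. With $p=\theta/2\pi$, the Fourier coefficients of $e^J$ are $\sin(\pi p)/(\pi(p+k))$. Cauchy's determinant formula and the product formula for the sine give
$$\det_{1\le j,k\le\ell}\left[\frac{\sin\pi p}{\pi(p+j-k)}\right]
=\prod_{k\ge1}\Bigl(1-\frac{p^2}{k^2}\Bigr)^{\min(k,\ell)}=e^{-p^2\log\ell+O(1)}.$$
Since $\ell\asymp\log L$, this is the logarithmic factor in $\Phi_L$.
\end{proof}

To pass to the plane we use the FKG inequality, the domain Markov property, and the following known results \cite{DST,DM}. For (iii) see also \cite[Section~2]{CDH}.

\begin{proposition}\label{rsw}
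Let $1\le q\le4$. There are constants $c,C>0$ such that, for all $r\ge1$ and all boundary conditions $\xi$:
\begin{enumerate}
\item[(i)] With $\P^\xi_{4r}$-probability at least $c$, an open circuit in $B_{2r}$ surrounds $B_r$.
\item[(ii)] If $r'\ge2r$ and $A$ is a nonempty event depending on the edges of $B_r$, then $|\log(\P^\xi_{r'}[A]/\P[A])|\le C(r/r')^c$.
\item[(iii)] Under $\P$, the expected number of crossings of $B_{2r}\setminus B_r$ by the loops is at most $C$.
\item[(iv)] $\P[0\leftrightarrow z]\asymp\P[0\leftrightarrow\partial B_{|z|}]^2$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{plane}]
We may assume that $r$ is large, and we suppress rounding. Take $L=20r$. The box $B_{4r}$ embeds in the cylinder, and the cylinder measure restricted to it is a mixture of the measures $\P^\xi_{4r}$. So (ii) compares the cylinder with the plane inside $B_r$, and (i) and (iii) hold on the cylinder at scales up to $r$.

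First let $\theta=\pi/2$. The event $\{N_r=0\}$ is $\{0\leftrightarrow\partial B_r\}$, and it contains $\{N=0\}$. For the reverse comparison, chain together a bounded number of the circuits in (i). By FKG, with probability bounded below there is an open circuit around $0$ in $B_r$ which is connected to a noncontractible open circuit. If also $0\leftrightarrow\partial B_r$, then $N=0$. By FKG, (ii) and Theorem~\ref{cylinder},
$$\P[0\leftrightarrow\partial B_r]\asymp Z_L(\pi/2)\asymp\Phi_r(\pi/2).$$
The probability $\P^1_r[0\leftrightarrow\partial B_r]$ is at least $\P[0\leftrightarrow\partial B_r]$, and by (ii) it is at most a constant times $\P[0\leftrightarrow\partial B_{r/2}]$. With (iv), this proves \eqref{gasket}.

We next bound $N-N_r$. A loop counted by $N$ but not by $N_r$ meets either $\partial B_r$ or the part of the horizontal circle through $0$ that lies outside $B_r$. Cover this set by a bounded number of boxes of radius $r/16$ centered on it. Let $X$ be the total number of loop crossings of the annuli between these boxes and their concentric doubles. Then $N-N_r\le X$, the variable $X$ depends only on edges outside $B_{r/4}$, and $\E_L[X]=O(1)$.

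Now let $\mu\le\theta<\pi/2$. Put $y=\cos\theta/\cos\mu\in(0,1]$ and $f(r)=\E[y^{N_r}]$. By (ii),
$$Z_L(\theta)\le\E_L[y^{N_r}]\le Cf(r),$$
which is the lower bound in \eqref{mgf}. For the upper bound, note that for every $k\ge1$,
$$\E_L[y^{N_r}]\le y^{-k}Z_L(\theta)+\E_L\bigl[y^{N_{r/8}};X>k\bigr].$$
In the last term, condition on the edges outside $B_{r/4}$, and use (ii) and Markov's inequality. This gives
$$f(r)\le Cy^{-k}\Phi_r(\theta)+\frac Ck\,f(r/8),$$
with $C$ independent of $k$ and $r$. The ratio $\Phi_{r/8}/\Phi_r$ is bounded. So if we fix $k$ large enough, induction on the scale shows that $f(r)/\Phi_r(\theta)$ is bounded. This proves \eqref{mgf}.

For \eqref{mean}, note that $\log(Z_L/\Phi_L)$ is analytic in a fixed neighborhood of $\theta=\mu$, and its real part is bounded there by Theorem~\ref{cylinder}. Its first two derivatives at $\mu$ are therefore bounded. We have
$$\E_L[N]=-\cot\mu\,(\log Z_L)'(\mu)\quad(\mu>0),\qquad \E_L[N]=-(\log Z_L)''(0)\quad(\mu=0).$$
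So $\E_L[N]$ equals the right side of \eqref{mean}, and so does $\E_L[N_r]$, since $\E_L[X]=O(1)$. By (iii) and a covering as above, $\E[N_m-N_{m/2}]=O(1)$ for every $m$. By (ii), for $m\le r$ the expectations of $N_m-N_{m/2}$ on the cylinder and in the plane differ by $O((m/r)^c)$. Summing over $m=r,r/2,r/4,\dots$ gives $\E[N_r]=\E_L[N_r]+O(1)$.
\end{proof}

\section{Open problems}

We have not shown that the ratios in Theorem~\ref{plane} converge. We expect that $\P[0\leftrightarrow z]/\Phi_{|z|}(\pi/2)^2$ has a limit with a closed form, as it does for $q=2$. For $q<1$ our results hold only on the cylinder, since we have no substitute for FKG and Proposition~\ref{rsw}.

The predictions of Cardy and Ziff, Kenyon and Wilson, and Duplantier also concern the dilute $O(n)$ model on the hexagonal lattice, for which $\kappa\le4$. Our method does not settle that case. A marked row of the integrable dilute model has $2L+1$ coefficients, while the argument of Lemma~\ref{marked} supplies only $L$ equations for them. We do not know what should replace the missing equations.

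\end{document}
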